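# A universal bound on the order of a cosmetic crossing change

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no knot in $S^3$ admits a cosmetic generalized crossing change of order $q$ with $|q|\ge 72$. We also reduce the generalized cosmetic crossing conjecture to hyperbolic knots and hyperbolic crossing links for every $|q|\ge3$, improving Balm's bound $|q|\ge6$. For all orders, including ordinary crossing changes, we give a universal restriction on the cusp shape of a hyperbolic counterexample. The main tool is an explicit estimate for the real-valued $\eta$-invariant under Dehn filling.

## 1. Introduction

Knots are oriented and lie in $S^3$. A *crossing disk* for $K$ is a disk $D$ whose interior meets $K$ transversely in two points of opposite sign. Its boundary $L$ is a *crossing circle*. Let $K_q$ be the knot obtained by $(-1/q)$-surgery on $L$.

The circle $L$ is *nugatory* if it bounds a disk disjoint from $K$, or equivalently if $K\cup L$ is split. It is *cosmetic of order $q\neq0$* if it is not nugatory and $K_q$ is isotopic to $K$. The generalized cosmetic crossing conjecture says that this never happens. The case $|q|=1$ is Problem 1.58 on Kirby's list.

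### Previous results

The conjecture is known for several classes of knots:

- the unknot (Scharlemann–Thompson [ST]);
- two-bridge knots (Torisu [To], who also reduced the problem to prime knots);
- fibered knots (Kalfagianni [Ka]);
- certain satellites of winding number zero (Balm–Kalfagianni [BK]);
- genus one knots with nontrivial Alexander polynomial (Ito [It]);
- knots whose branched double cover is an L-space (Lee [Le], extending Lidman–Moore [LM]).

For arbitrary knots, Balm [Ba] showed that a cosmetic change of order $|q|\ge6$ on a satellite passes to a pattern knot, and so reduced these orders to hyperbolic knots. Lee [Le] showed that a cosmetic crossing arc lifts to a null-homologous knot in the branched double cover.

Kotelskiy, Lidman, Moore, Watson and Zibrowius [KLMWZ] proved the conjecture asymptotically. For each non-nugatory $L$ there is a number $n_0$, *depending on $K\cup L$*, such that the knots $K_n$ with $|n|\ge n_0$ are distinct. The effective bounds of Futer–Purcell–Schleimer [FPS] on cosmetic fillings also depend on the manifold, through its systole. To my knowledge, no order $q$ was previously excluded for all knots.

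### New results

**Theorem A.** *No knot in $S^3$ admits a cosmetic generalized crossing change of order $q$ with $|q|\ge72$.*

Thus, for every non-nugatory crossing circle, $K_m$ and $K_n$ are distinct whenever $|m-n|\ge72$.

We use Balm's notion of pattern. If a companion torus of $K$ bounds the solid torus $V\supset K$, a *pattern knot* is the image of $K$ under a re-embedding of $V$ as an unknotted solid torus, with any framing. As in [Ba, Corollary 3.4], we allow this operation to be repeated. An *iterated pattern* is the result of finitely many such steps, possibly none.

**Theorem B.** *Suppose $K$ has a cosmetic crossing circle of order $q$ with $|q|\ge3$. Then some iterated pattern $K'$ of $K$ has a cosmetic crossing circle $L'$ of order $q$ such that both $K'$ and $K'\cup L'$ are hyperbolic. Moreover, $K$ is not a cable knot.*

An equivalence of knots may permute several companion tori. We therefore remove these tori together, and make no claim about the intermediate patterns.

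The *normalized length* $\hat L(s)$ of a slope $s$ on a cusp is its length when the flat cusp torus is scaled to have area one.

**Theorem C.** *Suppose $K\cup L$ is hyperbolic and $L$ is cosmetic of any order $q\ne0$. Let $\mu,\lambda$ be the meridian and longitude of $L$. Then $\hat L(\mu)^2$ and $\hat L(\mu-q\lambda)^2$ are both at most $89$, and one of them is at most $58$. Consequently $|q|\le71$.*

Theorems B and C immediately imply Theorem A. We do not settle the conjecture for $1\le|q|\le71$.

The proof of Theorem C has two parts. If both slopes are long, the $\eta$-invariants of the two fillings differ by roughly $q/3$. If one slope is very long and the other is not, the volumes differ. Asymptotic formulas for $\eta$ under Dehn filling of a fixed manifold are due to Yoshida [Yo] and Meyerhoff–Neumann [MN]. We need an estimate that is uniform in the manifold, and we derive one from the cone deformations of Hodgson and Kerckhoff.

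## 2. Cone deformations and volume

In Sections 2 and 3, $M$ is an oriented finite-volume hyperbolic 3-manifold with one cusp. Its cusp torus is $T$, and $(s,\lambda)$ is a basis of $H_1(T)$. We identify constant 1-forms on $T$ with linear functions on $H_1(T;\mathbb R)$.

Suppose $\hat L(s)^2\ge58$, so that $\hat L(s)>7.5832$. We use the following results of Hodgson and Kerckhoff.

**(H1)** There is a smooth family of hyperbolic cone metrics on $M(s)$, with cone angle $\alpha\in(0,2\pi]$ along the core of the filling. It converges to the complete structure on $M$ as $\alpha\to0$. The maximal tube about the core has radius $R$ with $\tanh R\ge1/\sqrt3$ throughout. See [HK2, Theorem 1.1 and its proof in §5].

On the tube the metric is
$$dr^2+\sinh^2 r\;a^2+\cosh^2 r\;b^2,\qquad a(s)=\alpha,\quad b(s)=0,\quad a(\lambda)=\theta,\quad b(\lambda)=\ell .$$
Here $\ell$ is the length of the core and $\theta\in\mathbb R$. Put $w=(\ell+i\theta)/\alpha$.

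**(H2)** We have $\alpha\ell\ge3.3957\tanh R/\cosh2R$. Also $\alpha/\ell\to\hat L(s)^2$ as $\alpha\to0$. See [HK1, §§4–5].

**(H3)** By Schläfli's formula, $\operatorname{vol}M-\operatorname{vol}M(s)=\frac12\int_0^{2\pi}\ell\,d\alpha$. See [HK1, §6].

**(H4)** We have $|dw/d\alpha|\le \operatorname{Re}w/(\alpha\sinh^2R)$.

Statement (H4) is the complex form of the estimate in [HK1, §2]; see also [Ma, §4.3]. In the notation of [HK1], the deformation near the core has standard part $-\omega_m/(4\alpha^2)+(x+iy)\omega_l$. Put $\zeta=4\alpha^2(x+iy)$ and $\sigma=\sinh^2R$. Lemma 2.1 of [HK1] gives $dw/d\alpha=\zeta\operatorname{Re}w/\alpha$. Their inequality $b_R(\eta_0,\eta_0)\ge0$ reads
$$\sigma(2\sigma+3)|\zeta|^2-2\operatorname{Re}\zeta\le(2\sigma+1)/\sigma ,$$
which implies $|\zeta|\le1/\sigma$.

**Lemma 2.1.** *If $\hat L(s)^2\ge58$, then $\int_0^{2\pi}|dw/d\alpha|\,d\alpha<0.06$. If $\hat L(s)^2\ge89$, then $\operatorname{vol}M-\operatorname{vol}M(s)<0.1477$.*

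*Proof.* Put $c=1.021$, $\Lambda=\hat L(s)^2$ and $\tau=\tanh R$. By (H1) and (H2),
$$\frac1{\sinh^2R}\le\alpha\ell\,\frac{1+\tau^2}{3.3957\,\tau^3}\le2c\,\alpha\ell .$$
So (H4) gives $|dw/d\alpha|\le2c\alpha(\operatorname{Re}w)^2$. The function $u=1/\operatorname{Re}w=\alpha/\ell$ therefore satisfies $|du/d\alpha|\le2c\alpha$, and hence $u\ge\Lambda-c\alpha^2$. Since $4\pi^2c<40.31$,
$$\int_0^{2\pi}\Big|\frac{dw}{d\alpha}\Big|\,d\alpha\le\int_0^{2\pi}\frac{2c\alpha\,d\alpha}{(\Lambda-c\alpha^2)^2}<\frac1{58-40.31}<0.06 .$$
By (H3), the volume drop is
$$\int_0^{2\pi}\frac{\alpha\,d\alpha}{2u}\le\frac1{4c}\log\frac{\Lambda}{\Lambda-4\pi^2c}.$$
The right side decreases with $\Lambda$ and equals $0.14767\ldots$ at $\Lambda=89$. ∎

For short slopes there may be no cone deformation. Instead we use Perelman's theorem, in the manner of Agol–Storm–Thurston [AST]: on a closed hyperbolic 3-manifold, every metric of scalar curvature at least $-6$ has at least the hyperbolic volume.

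**Lemma 2.2.** *If $M(s)$ is hyperbolic and $\hat L(s)^2\le58$, then $\operatorname{vol}M-\operatorname{vol}M(s)>0.1479$.*

*Proof.* The maximal cusp torus of $M$ has area at least $3.35$ by Cao–Meyerhoff [CM]. Cut off the cusp along a torus of area $A<3.35$. This removes volume $A/2$.

Define $R$ by $2\pi\sinh R=\hat L(s)\sqrt A$. Glue in a nonsingular hyperbolic tube of radius $R$ with meridian $s$, choosing its core length and twist so that the two flat boundary tori are isometric. The tube has volume $(A/2)\tanh R$.

Near the seam $r=R$ the metric has the form $dr^2+e^{2x(r)}a^2+e^{2y(r)}b^2$. Here $(x',y')=(\coth r,\tanh r)$ for $r<R$, and $(x',y')=(1,1)$ for $r>R$. A smooth metric of this form has scalar curvature
$$-2\big((x+y)''+Q(x',y')\big),\qquad Q(u,v)=u^2+uv+v^2 .$$
Since $\coth R+\tanh R>2$, the function $(x+y)'$ jumps downward at the seam. Thus $(x+y)''+Q(x',y')\le3$ as distributions.

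As $Q$ is convex, this inequality survives mollification of $x$ and $y$. Patch the mollified functions to the original ones using a fixed cutoff that varies only away from the seam, where the convergence is smooth. We obtain smooth metrics on $M(s)$ with scalar curvature at least $-6-o(1)$ and with volumes converging to that of the glued metric. After rescaling, Perelman's theorem gives
$$\operatorname{vol}M-\operatorname{vol}M(s)\ge\frac A2(1-\tanh R)=\frac A2\left(1-\Big(1+\frac{4\pi^2}{A\hat L(s)^2}\Big)^{-1/2}\right).$$
Let $A\to3.35$. The right side decreases with $\hat L(s)$ and equals $0.14796\ldots$ when $\hat L(s)^2=58$. ∎

## 3. A uniform estimate for the $\eta$-invariant

Let $\eta$ be the Atiyah–Patodi–Singer invariant of a closed oriented Riemannian 3-manifold [APS]. It is a real number, and it changes sign with the orientation. If $W$ is a compact oriented 4-manifold whose metric is a product near the boundary, then
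$$\eta(\partial W)=\tfrac13\int_Wp_1-\operatorname{sign}W. \tag{1}$$
For a smooth family of metrics on $Y$, with Levi-Civita connections $\nabla$ and curvatures $\Omega$, this gives
$$\dot\eta=\pm\frac1{12\pi^2}\int_Y\Theta,\qquad\Theta=\operatorname{tr}(\dot\nabla\wedge\Omega), \tag{2}$$
with a universal sign. Dots denote derivatives in the parameter.

The form $\Theta$ vanishes wherever the curvature is constant. Indeed, there $\Omega_{ij}$ is a fixed multiple of $e^i\wedge e^j$ in an orthonormal coframe, while $\dot\nabla$ is symmetric in its two lower indices.

By Mostow rigidity, the $\eta$-invariant of the hyperbolic metric is an invariant of the oriented homeomorphism type.

### 3.1. Torus-invariant metrics

Consider a family of metrics on $[0,1]\times T$ of the form
$$\nu(r)^2dr^2+f(r)^2a^2+h(r)^2b^2, \tag{3}$$
where $a,b$ are independent constant 1-forms. The forms $a,b$ and the *profile* $(\nu,f,h)$ may all depend on the parameter. Put $F=f'/\nu$ and $H=h'/\nu$.

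**Lemma 3.1.**
$$\Theta=-d\Big[\big(F^2-FHf/h\big)\,a\wedge\dot a+\big(H^2-FHh/f\big)\,b\wedge\dot b\Big].$$

*Proof.* In the coframe $e=(\nu\,dr,fa,hb)$, the connection and curvature forms are
$$\omega_{21}=Fa,\qquad\omega_{31}=Hb,\qquad\omega_{23}=0,$$
$$\Omega_{21}=dF\wedge a,\qquad\Omega_{31}=dH\wedge b,\qquad\Omega_{23}=-FH\,a\wedge b .$$
Write $\dot e=\xi e$. In this coframe $\dot\nabla=\dot\omega+d\xi+[\omega,\xi]$. The Bianchi identity then gives $\Theta=\operatorname{tr}(\dot\omega\wedge\Omega)+d\operatorname{tr}(\xi\Omega)$. The two terms are computed from
$$\operatorname{tr}(\dot\omega\wedge\Omega)=-d(F^2)\wedge a\wedge\dot a-d(H^2)\wedge b\wedge\dot b,$$
$$\operatorname{tr}(\xi\Omega)=(\xi_{23}-\xi_{32})FH\,a\wedge b=FH\Big(\frac fh\,a\wedge\dot a+\frac hf\,b\wedge\dot b\Big).\qquad∎$$

A *cap with meridian $s$* is a metric (3) that closes up smoothly at $r=0$ to a solid torus with meridian $s$. Explicitly, we require that $b(s)=0$, that $\nu,h$ are positive and even at $0$, and that $f$ is odd at $0$ with $|a(s)|F(0)=2\pi$. Its *twist* is $\kappa=a(\lambda)/a(s)$.

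Lemma 3.1 has two consequences.

**(a)** If $a,b$ are fixed, then $\Theta=0$. So changing the profile in the interior of a cap, or of a region (3), does not change $\eta$. To see this, interpolate linearly between the profiles.

**(b)** A family of caps with meridian $s$ contributes
$$\pm\frac13\Big(1-\frac{J\,a(s)^2}{4\pi^2}\Big)\dot\kappa \tag{4}$$
to (2), where $J$ is the boundary value of $F^2-FHf/h$. The sign depends only on orientations. This follows from Stokes' theorem, since $b\wedge\dot b=0$, $\int_Ta\wedge\dot a=\pm a(s)^2\dot\kappa$, and $F(0)^2a(s)^2=4\pi^2$.

For a flat metric $G$ on $T$, let $C_s(G)$ be a cap with meridian $s$ in which $a,b$ are $G$-orthonormal and $f=h=1$ near the boundary. It has a product collar, and
$$J=0,\qquad\kappa=G(s,\lambda)/G(s,s).$$

Now truncate the cusp of $M$. Attach a neck of the form (3), with $f=h$, that passes from the cusp metric to a flat product. Call the result $M^\circ$. It does not depend on any slope, and its boundary metric $G_M$ is similar to the cusp metric. Write $C_s=C_s(G_M)$.

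**Lemma 3.2.** *If $\hat L(s)^2\ge58$, then $|\eta(M(s))-\eta(M^\circ\cup C_s)|<0.02$.*

*Proof.* In the cone metric of angle $\alpha$, replace a tube about the core by a cap that has the same forms $a,b$ and agrees with the cone metric near its boundary. Call the resulting smooth metric $g_\alpha$. By (a), $\eta(g_\alpha)$ depends neither on the profile nor on the radius of the replaced tube. In particular, $\eta(g_{2\pi})=\eta(M(s))$.

Locally in $\alpha$, choose the $g_\alpha$ as a smooth family with fixed coordinates on the cap. Outside the cap the metric is hyperbolic, so $\Theta=0$ there. On the boundary of the cap, $J=\cosh^2r-\sinh^2r=1$. Also $a(s)=\alpha$ and $\kappa=\operatorname{Im}w$. By (4),
$$\Big|\frac{d}{d\alpha}\eta(g_\alpha)\Big|\le\frac13\Big|\frac{dw}{d\alpha}\Big| .$$
By Lemma 2.1, the total variation of $\eta(g_\alpha)$ is less than $0.02$.

To find the limit as $\alpha\to0$, cut along the tube boundary of a fixed small area. As in Thurston's Dehn filling theorem, the part outside converges smoothly, after diffeomorphisms, to a truncation of $M$. The tube coordinates on a collar converge to cusp coordinates.

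After rescaling, $a$ and $b$ converge to an orthonormal coframe of the cusp torus with $b(s)=0$. So the caps can be chosen to converge smoothly too. By (a), the limiting cap can be replaced by the neck followed by $C_s$. Hence $\eta(g_\alpha)\to\eta(M^\circ\cup C_s)$. ∎

### 3.2. Comparing two caps

The next lemma is a standard cut-and-paste property of $\eta$; compare [MR].

**Lemma 3.3.** *Let $A$ be a compact oriented Riemannian 3-manifold whose oriented boundary is the flat torus $(T,G_M)$, with a product collar. For fixed slopes $s,s'$, the difference*
$$\eta(A\cup C_{s'})-\eta(A\cup C_s)$$
*depends on $A$ only through the kernel of $H_1(T;\mathbb R)\to H_1(A;\mathbb R)$.*

*Proof.* Take a hexagon with a metric that has right angles and is a product near each side. Form $W$ by attaching $A\times I$, $C_s\times I$ and $C_{s'}\times I$ to $T\times(\text{hexagon})$ along alternate sides.

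The boundary of $W$ consists of $A\cup C_{s'}$, of $-(A\cup C_s)$, and of a union of the two caps, which does not involve $A$. A flat cylinder is inserted in each of these, but this does not affect $\eta$, by (a).

The form $p_1$ vanishes on $W$, because $W$ is locally a Riemannian product with a line. By Wall's non-additivity theorem [Wa], $\operatorname{sign}W$ depends only on the three kernels in $H_1(T;\mathbb R)$. Now apply (1). ∎

**Proposition 3.4.** *Suppose $\lambda$ is null-homologous in $M$. Let $s'=s+n\lambda$, and suppose that $\hat L(s)^2\ge58$ and $\hat L(s')^2\ge58$. Then*
$$|\eta(M(s'))-\eta(M(s))|\ge\frac{|n|}3\left(1-\frac{\hat L(\lambda)^2}{\hat L(s)\hat L(s')}\right)-0.04 .$$

*Proof.* By Lemma 3.3 we may replace $M^\circ$ by the cap $C_\lambda$, suitably oriented:
$$\eta(M^\circ\cup C_{s'})-\eta(M^\circ\cup C_s)=\eta(C_\lambda\cup C_{s'})-\eta(C_\lambda\cup C_s). \tag{5}$$

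We compute $\eta$ of the sphere $C_\lambda(G)\cup C_s(G)$ for every flat metric $G$. Identify $(H_1(T;\mathbb R),G)$ isometrically with $\mathbb C$, and put $z=s/\lambda$. The twists of the two caps are
$$\frac{G(s,\lambda)}{G(\lambda,\lambda)}=\operatorname{Re}z,\qquad\frac{G(s,\lambda)}{G(s,s)}=\operatorname{Re}\frac1z .$$
If $s\perp\lambda$, both twists vanish. In that case the reflection $s\mapsto-s$, $\lambda\mapsto\lambda$ extends to an orientation-reversing isometry, so $\eta=0$. Integrating (4) along a path of flat metrics gives
$$\eta(C_\lambda(G)\cup C_s(G))=\tfrac13\big(\varepsilon_1\operatorname{Re}z+\varepsilon_2\operatorname{Re}(1/z)\big),\qquad\varepsilon_i=\pm1 .$$

An orientation-preserving linear map of $T$ takes $(s,\lambda)$ to $(s',\lambda)$. So the same formula, with the same signs, holds for $s'$ with $z+n$ in place of $z$. Hence (5) equals
$$\frac13\Big(\varepsilon_1n-\varepsilon_2\operatorname{Re}\frac{n}{z(z+n)}\Big).$$
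Finally, $|z|=\hat L(s)/\hat L(\lambda)$ and $|z+n|=\hat L(s')/\hat L(\lambda)$. Apply Lemma 3.2 to $s$ and to $s'$. ∎

## 4. Proof of Theorem C

Let $N$ be the complement of $K\cup L$. The twice-punctured crossing disk is an essential thrice-punctured sphere in $N$, so it can be made totally geodesic [Ad]. An embedded cusp neighborhood in the thrice-punctured sphere has boundary length at most $4$. Thus $\lambda$ has length at most $4$ on the maximal cusp of $L$. That cusp torus has area at least $\sqrt3/2$, since its shortest translation has length at least $1$. Therefore
$$\hat L(\lambda)^2\le32/\sqrt3<19 .$$

Fill the cusp of $K$ along a long slope $r$. By Thurston's Dehn filling theorem, the result $M$ is hyperbolic with one cusp. Its cusp shape tends to that of $L$ in $N$ as the length of $r$ grows. So we may assume $\hat L(\lambda)^2<19$ in $M$.

Put $s=\mu$ and $s'=\mu-q\lambda$. Since $\operatorname{lk}(K,L)=0$, the class $\lambda$ is null-homologous in $M$, and
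$$M(s)=S^3_r(K),\qquad M(s')=S^3_r(K_q).$$
These manifolds are homeomorphic preserving orientation.

If $\hat L(s)^2$ and $\hat L(s')^2$ were both at least $58$, Proposition 3.4 would give
$$0=|\eta(M(s'))-\eta(M(s))|\ge\tfrac13\big(1-\tfrac{19}{58}\big)-0.04>0 .$$
So one of them is less than $58$. If the other were at least $89$, then both fillings would be hyperbolic, with equal volumes. This contradicts Lemmas 2.1 and 2.2.

Letting the length of $r$ tend to infinity gives the stated bounds in $N$. On a flat torus of area one, the intersection number of two slopes is at most the product of their lengths. Hence
$$|q|\le\sqrt{58\cdot89}<72 .\qquad∎$$

## 5. Proof of Theorem B

Write $E(\cdot)$ for the exterior of a knot or link. Let $L=\partial D$ be cosmetic of order $q$ for $K$. Then $N=E(K\cup L)$ is irreducible.

The knots $K$ and $K_q$ agree outside a small ball around $D$. The circle $L$ is cosmetic of order $-q$ for $K_q$, with the same link exterior. So the sign of $q$ is immaterial, and we may exchange $K$ and $K_q$. We may also shrink $D$ to a neighborhood of any arc in $D$ joining the two points of $K\cap D$.

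### 5.1. Tori that miss the crossing disk

The following is a variant of [KL, Lemma 4.6] and [Ba, Lemma 2.5].

**Lemma 5.1.** *The knot $K$ is nontrivial. If a torus $F$ is disjoint from $K\cup D$ and incompressible in $N$, then it is essential in both $E(K)$ and $E(K_q)$.*

*Proof.* Let $S$ be a Seifert surface for $K$ of least genus among those missing $L$. By Gabai [Ga, Corollary 2.4], $S$ remains genus-minimizing in all but at most one filling of $L$. Since $K$ and $K_q$ have the same genus, $S$ is a minimal genus Seifert surface for $K$.

The intersection $S\cap D$ contains exactly one arc $\gamma$. Shrink $D$ to a thin neighborhood of $\gamma$. If $\gamma$ cut a disk off $S$, the boundary of a neighborhood of that disk would show that $L$ is nugatory. So $\gamma$ is essential in $S$, and in particular $K$ is nontrivial.

By symmetry it suffices to show that $F$ is essential in $E(K)$. The side $E$ of $F$ away from $K\cup D$ has incompressible boundary. Hence the other side $V$ is a solid torus. By surgery on innermost disks of $F$, which leaves $\gamma$ untouched, arrange that all circles of $S\cap F$ are essential in $F$.

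Suppose $F$ compresses in $E(K)$. Then $V$ has a meridian disk missing $K$. We find one that misses $K\cup\gamma$. This contradicts incompressibility in $N$.

If a component of $S\cap V$ is a disk, it is such a meridian disk. Otherwise, note that $S\cap F$ is null-homologous in both $E$ and $V$, hence in $F$. We can therefore replace $S\cap E$ by annuli near $F$, obtaining an oriented surface in $V$ with boundary $K$.

The Euler characteristic does not decrease, because $S\cap E$ has no disk components. No spheres are created. So the component $S'$ containing $K\cup\gamma$ has minimal genus and is incompressible. An innermost disk argument now makes the meridian disk disjoint from $S'$, as required.

Finally, suppose $F$ is boundary parallel, so that $K$ is a core of $V$. The component of $S\cap V$ containing $K\cup\gamma$ is $\pi_1$-injective in $E(K)$ and lies in a copy of $T^2\times I$. It is therefore an annulus. But then $\gamma$ cuts off a disk, a contradiction. ∎

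### 5.2. Local knots and companion tori

A *local knot* is a ball that misses $L$ and meets $K$ in a single knotted arc.

Let $(B,t)$ be the two-string tangle outside a small ball around $D$, and let $Z$ be its branched double cover. By the Montesinos trick, the branched double covers $\Sigma(K)$ and $\Sigma(K_q)$ are fillings of $Z$ along slopes at distance $2|q|$. If there are no local knots, then $(B,t)$ is rational or prime, so $Z$ is irreducible [Li, Theorem 5].

The next lemma is essentially Torisu's reduction [To].

**Lemma 5.2.** *There is a prime summand of $K$ that has a cosmetic crossing circle of order $q$ with no local knots.*

*Proof.* Given a local knot, we first choose $D$ disjoint from it. If its boundary sphere meets $D$, take a disk on the sphere that is innermost and meets $K$ at most once. The subdisk of $D$ with the same boundary meets $K$ equally often. This follows from linking numbers and the fact that $L$ is not nugatory. Exchanging the two disks reduces the number of intersection circles.

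Once $D$ misses the ball, untie the local knot. We get $K=A\#C$ and $K_q=A_q\#C$. Unique factorization shows that $A_q$ is isotopic to $A$. The link $A\cup L$ is not split, since $K\cup L$ is not. The genus drops, so after finitely many steps no local knots remain.

The resulting knot is nontrivial by Lemma 5.1. If it were composite, the irreducible manifold $Z$ would have two reducible fillings at distance $2|q|\ge2$. By Gordon–Luecke [GL2], such fillings have distance at most $1$. ∎

A prime summand of a composite knot is a pattern for it, by way of a swallow-follow torus. So from now on **we assume that $K$ is prime, that there are no local knots, and that $|q|\ge3$.**

We use the following theorem of Gordon [Go, Theorem 1.1]. Suppose an irreducible 3-manifold contains two essential punctured tori whose boundary slopes, on the same torus, have distance $\Delta\ge6$. Then the manifold is $W(2)$ with $\Delta=6$, or $W(-5/2)$ with $\Delta=7$, or one of $W(1)$, $W(-5)$ with $\Delta=8$. Here $W(k)$ is the $k$-filling of one boundary component of the Whitehead link exterior.

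Balm applies this theorem in $N$. We apply it in $Z$, where the distance is doubled.

**Lemma 5.3.** *After possibly exchanging $K$ and $K_q$, the JSJ tori of $E(K)$ can be isotoped off $D$.*

*Proof.* Write $K_0=K$. For $i\in\{0,q\}$, let $\mathcal T_i$ be the union of the JSJ tori of $E(K_i)$. Isotope $\mathcal T_i$ to meet the ball around $D$ in as few disks as possible, each separating the two strands of $K_i$. Suppose that both $\mathcal T_0$ and $\mathcal T_q$ meet the ball.

By minimality and irreducibility of $E(K_i)$, the surface $\mathcal T_i\cap B$ is incompressible in $B-t$. Also, no disk with boundary on $\mathcal T_i$ and interior disjoint from $\mathcal T_i$ meets $K_i$ exactly once. If its boundary were inessential, we would obtain a sphere meeting $K_i$ once. If its boundary were essential, $K_i$ would be composite.

By the equivariant loop theorem, the preimage of $\mathcal T_i\cap B$ is incompressible in $Z$. Likewise, the preimage of $\mathcal T_i$ is incompressible in $\Sigma(K_i)$. Each separating disk lifts to two meridian disks of the filling solid torus. Thus both filling slopes on $\partial Z$ are boundary slopes of essential punctured tori, and both fillings are toroidal.

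The distance $2|q|$ is even and at least $6$. By Gordon's theorem, $Z=W(k)$ with $k\in\{2,1,-5\}$. The $p/a$-filling of $W(k)$ has first homology $\mathbb Z/k\oplus\mathbb Z/p$. Our two fillings have homology of the same odd order. Hence $k\ne2$, and the two slopes are $p/a$ and $p/a'$ with $p>0$ odd.

Now $8=p|a-a'|$. So $p=1$, and we may assume $|a|\ge4$. The $1/a$-filling of $W(k)$ is $k$-surgery on a hyperbolic twist knot. By Brittenham–Wu [BW], the toroidal slopes of such a knot lie in $\{0,\pm4\}$. Since $k\in\{1,-5\}$, this is a contradiction. ∎

### 5.3. The outermost piece

Let $X$ be the JSJ piece of $E(K)$ containing $\partial E(K)$. Since $K$ is prime, $X$ is hyperbolic, a torus knot exterior, or a cable space. In particular it has no essential tori. Moreover,
$$E(K)=X\cup E_1\cup\dots\cup E_k,\qquad k\ge0,$$
where the $E_j$ are disjoint exteriors of nontrivial knots; see [Bu]. Let $\mu_j,\lambda_j$ be the meridian and longitude of $E_j$.

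By Lemma 5.3 we may assume that $D$ misses every $E_j$. Let $X_q$ be the closure of $E(K_q)-\bigcup E_j$.

**Lemma 5.4.** *There is an orientation-preserving homeomorphism $\varphi$ of $S^3$ that takes the oriented knot $K$ to $K_q$ and takes $X$ to $X_q$. It permutes the $E_j$, and sends each pair $(\mu_j,\lambda_j)$ to $\pm(\mu_{j'},\lambda_{j'})$ for the corresponding index $j'$.*

*Proof.* Take a family of disjoint, pairwise non-parallel essential tori in $E(K)$ of the largest possible size. Up to isotopy, any such family contains the JSJ tori, and its complementary piece next to the knot is $X$. So we may place all its members in $\bigcup E_j$.

By Lemma 5.1, these tori are essential in $E(K_q)$. They remain pairwise non-parallel, because every complementary piece not adjacent to the knot is unchanged. Since $E(K_q)\cong E(K)$, they form a family of the largest size in $E(K_q)$ as well. Thus $X_q$ is the JSJ piece next to $K_q$.

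Uniqueness of the JSJ decomposition gives $\varphi$. The last assertion holds because $\varphi$ is an orientation-preserving homeomorphism of $S^3$. ∎

**Lemma 5.5.** *The exterior $P$ of $L$ in $X$ is hyperbolic.*

*Proof.* The manifold $P$ is a piece of $N$ cut along incompressible tori. So it is irreducible and has incompressible boundary, and the pair of pants $D^\circ=D\cap P$ is essential in it.

Suppose $P$ were Seifert fibered. Its base would be orientable, since $P\subset S^3$, and $D^\circ$ would be horizontal. The two boundary circles of $D^\circ$ on $\partial E(K)$ would then be coherently oriented, which they are not.

By Thurston's hyperbolization theorem, it remains to exclude an essential torus $F\subset P$. Such a torus is incompressible in $N$. Isotope it so that all circles of $F\cap D^\circ$ are essential in both surfaces.

*Case 1: $F\cap D=\emptyset$.* By Lemma 5.1, $F$ is essential in $E(K)$. So it is parallel in $X$ to some $\partial E_j$. The product region misses the connected set $K\cup D$, and so lies in $P$. This is a contradiction.

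*Case 2: some circle surrounds exactly one point of $K\cap D$.* An innermost such circle bounds a disk $\delta\subset D$ meeting $K$ once. It is a meridian disk of a solid torus $V\supset K$ bounded by $F$. Compressing $F$ along $\delta$ gives a sphere that misses $L$ and meets $K$ twice. On its side away from $L$, the arc of $K$ is unknotted.

If $L\subset V$, this says that $V$ is unknotted, so $F$ compresses in $N$. If $L\not\subset V$, it says that $K$ is a core of $V$, so $F$ is parallel to $\partial E(K)$. Both are impossible.

*Case 3: $F\cap D\neq\emptyset$, and all circles are parallel to $L$ in $D^\circ$.* The innermost circle bounds a disk $D_1\subset D$ containing both points of $K\cap D$. It is a meridian disk of a solid torus $V\supset K$ bounded by $F$. The winding number of $K$ in $V$ is zero. No meridian disk of $V$ misses $K$, since $L$ is not nugatory.

Suppose $V$ is unknotted. The complementary solid torus must contain $L$, since $F$ is incompressible in $N$. It contains no $E_j$, since $\partial E_j$ is incompressible in $E(K)$. The outermost annulus of $D-F$ shows that $L$ is its core. Then $F$ is boundary parallel in $P$, a contradiction.

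So $V$ is knotted. Then $F$ is essential in $E(K)$, and is parallel in $X$ to some $\partial E_j$. As the winding number is zero, $X$ is not a cable space, so it is hyperbolic.

Extend $D_1$ across the product region to a meridian disk of $S^3-\operatorname{int}E_j$. Twisting $q$ times along this disk gives a homeomorphism $\psi\colon X\to X_q$. It is the identity on $\partial E_i$ for $i\neq j$. On $H_1(\partial E_j)$ it acts by the shear
$$\mu_j\mapsto\mu_j,\qquad\lambda_j\mapsto\lambda_j\pm q\mu_j .$$
By Lemma 5.4, the first power of $\varphi^{-1}\psi\colon X\to X$ that preserves $\partial E_j$ acts on $H_1(\partial E_j)$ by plus or minus this shear. So it has infinite order. But the mapping class group of a finite-volume hyperbolic 3-manifold is finite. This is a contradiction. ∎

### 5.4. Completion of the proof

For a large integer $m$, replace each $E_j$ by a solid torus with meridian $\lambda_j+m\mu_j$.

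Perform these replacements one at a time. The slope $\lambda_j+m\mu_j$ meets $\mu_j$ once. So each step produces $S^3$ again, and re-embeds the solid torus complementary to $E_j$ as an unknotted one. The remaining $E_i$ keep their meridians, because a nontrivial knot exterior has only one $S^3$ filling [GL1].

If $k\ge2$, then $X$ is hyperbolic, and for large $m$ so are its partial fillings. Hence the remaining tori stay essential at each step. The final knot $K'$ is therefore an iterated pattern of $K$.

The disk $D$ is untouched, so its boundary is a crossing circle $L'$ for $K'$. By Lemma 5.4, $\varphi$ permutes the filling slopes. It therefore extends to an orientation-preserving homeomorphism of $S^3$ taking $K'$ to $K'_q$.

By Lemma 5.5 and Thurston's Dehn filling theorem, $K'\cup L'$ is hyperbolic for large $m$. In particular it is not split. Thus $L'$ is cosmetic of order $q$.

If $X$ were a torus knot exterior or a cable space, then $K'$ would be a torus knot. Torus knots are fibered, and fibered knots have no cosmetic crossing circles of any order [Ka]. So $X$ is hyperbolic. It follows that $K$ is not a cable knot, and that $K'$ is hyperbolic for large $m$. This proves Theorem B, and with Theorem C it proves Theorem A. ∎
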